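\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[The approximation conjecture for hyperbolic groups]
{Characters, transfer operators and L\"uck's approximation conjecture for hyperbolic groups}
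\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a word-hyperbolic group. We prove that the von Neumann rank of every matrix over $\C[G]$, viewed as a function on the space of characters of $G$, is continuous at the regular character. In particular, $G$ satisfies L\"uck's approximation conjecture over $\C$, with no assumption on the approximating quotients. The proof uses no determinant bound. It describes kernel projections by transfer operators with compact coefficients. We give applications to twisted homology, Dehn fillings and $L^2$-multiplicities.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a free $G$-CW-complex of finite type and let $\Gamma_1\supseteq\Gamma_2\supseteq\cdots$ be normal subgroups of $G$ with trivial intersection. The spaces $X/\Gamma_n$ look more and more like $X$, and one expects that
\begin{equation}\label{eq:conj}
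 \lim_{n\to\infty} b_p^{(2)}(X/\Gamma_n;G/\Gamma_n)=b_p^{(2)}(X;G).
\end{equation}
L\"uck \cite{Luck94} proved this for subgroups of finite index. The general statement is the \emph{approximation conjecture}; see \cite[Ch.~13]{LuckBook} and \cite{JaikinSurvey}. Its algebraic form over $\C$ predicts that the von Neumann rank $\rk_G(T)$ of a matrix $T$ over $\C[G]$ is the limit of the ranks $\rk_{G/\Gamma_n}(T)$ of its images.

The known results are of two kinds. Those of the first kind restrict the quotients. Extending work of Schick \cite{Schick}, Elek and Szab\'o \cite{ElekSzabo} treated sofic quotients and rational coefficients, and Jaikin-Zapirain \cite{Jaikin} passed to complex coefficients. These theorems rest on arithmetic lower bounds for determinants. Results of the second kind restrict only $G$. Jaikin-Zapirain and L\'opez-\'Alvarez \cite{JL} proved the conjecture for virtually locally indicable groups. By Agol's theorem \cite{Agol} this covers the hyperbolic groups which act geometrically on CAT(0) cube complexes.

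Neither approach applies to hyperbolic groups in general. An infinite Kazhdan group, such as a cocompact lattice in $\mathrm{Sp}(n,1)$ with $n\geq 2$, is not virtually locally indicable, and there is no reason for its quotients to be sofic. In fact, there are hyperbolic groups whose group algebras in positive characteristic are not directly finite (see \cite[\S1.4]{BMM} and the references there), and these are not sofic themselves \cite{ElekSzaboDF}. We prove the conjecture for all hyperbolic groups, with or without torsion.

\begin{theorem}\label{thm:approx}
Let $G$ be a hyperbolic group. Let $(\Gamma_n)$ be a sequence of normal subgroups such that every $g\neq1$ lies in only finitely many of them. Then
\[
 \lim_{n\to\infty}\rk_{G/\Gamma_n}(T)=\rk_G(T)
\]
for every matrix $T$ over $\C[G]$, and \eqref{eq:conj} holds for every proper $G$-CW-complex of finite type.
\end{theorem}

The natural setting for this result is the space $\Ch(G)$ of characters of $G$, which was used for approximation problems by Farber \cite{Farber} and Kionke \cite{Kionke}. A character $\phi$ assigns a rank $\rk_\phi(T)$ and a nullity $\nul_\phi(T)$ to every matrix. The regular character $\reg$ gives $\rk_G$, and the indicator function of a normal subgroup $\Gamma$ gives $\rk_{G/\Gamma}$. The approximation theorems in \cite{Farber,Kionke} need arithmetic hypotheses on the characters. For a hyperbolic group and the regular limit, none is needed.

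\begin{theorem}\label{thm:main}
Let $G$ be a hyperbolic group and let $T$ be a matrix over $\C[G]$. The function $\phi\mapsto\rk_\phi(T)$ on $\Ch(G)$ is continuous at the regular character.
\end{theorem}

For instance, we may use unitary representations with infinite image and arbitrary fields of definition.

\begin{corollary}\label{cor:unitary}
Let $G$ be a hyperbolic group and let $V_n$ be finite dimensional unitary representations such that $\Tr(g\mid V_n)/\dim V_n\to0$ for all $g\neq1$. Then
\[
 \lim_{n\to\infty}\frac{\dim H_p(G,V_n)}{\dim V_n}=b_p^{(2)}(G)\qquad\text{for all }p.
\]
\end{corollary}

Petrosyan and Sun \cite{PS} studied the $L^2$-Betti numbers of Dehn fillings of virtually special groups. For cyclic fillings we obtain convergence without specialness.

\begin{corollary}\label{cor:filling}
Let $G$ be a torsion-free hyperbolic group and let $g\neq1$ be an element which is not a proper power. Then $b_p^{(2)}(G/\langle\!\langle g^n\rangle\!\rangle)\to b_p^{(2)}(G)$ for all $p$.
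\end{corollary}

The rank is lower semi-continuous for every group, so the problem is to bound it from above. We do this with a single auxiliary matrix.

\begin{theorem}\label{thm:certificate}
Let $G$ be a hyperbolic group. For every matrix $T$ over $\C[G]$ there is a finite matrix $Z$ over $\ell^1(G)$ such that
\[
 \rk_\phi(T)\leq\nul_\phi(Z)\qquad\text{for all }\phi\in\Ch(G),
\]
with equality for $\phi=\reg$.
\end{theorem}

\subsection*{Methods}
Let $Q=\sum_g Q_g\,g$ be the projection onto the $\ell^2$-kernel of $T$. If $Q$ had summable coefficients, we could take $Z=Q$. In general the series diverges in other representations of $G$. We show that $Q_g$ is computed by a product of operators on a Hilbert space, read off from a normal form of $g^{-1}$, and that all sufficiently long products are \emph{compact}. This allows us to replace the divergent series by a finite linear system over $\ell^1(G)$. The identity $TQ=0$ survives this replacement in every representation.

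Compactness comes from a weighted inequality for $T$, which we call the division theorem. Here we rely on two techniques of Bunina, Miasnikov and Muliarchyk \cite{BMM}, who proved the strong Atiyah conjecture for torsion-free subgroups of hyperbolic groups. They use a variational argument to construct an auxiliary operator which satisfies such an inequality, and a count of geodesic cuts to prove rapid decay of the associated projection. Lemma~\ref{lem:variational} and Proposition~\ref{prop:decay} are versions of their results, with essentially their proofs. The auxiliary operator need not have finite support, so a further argument is required to reach $T$ itself.

The use of compact restriction maps between spaces of local solutions is modelled on Ruelle's transfer operators \cite{Ruelle}, and Lemma~\ref{lem:compact} plays a role similar to Ancona's inequalities \cite{Ancona}. Reachable and unobservable subspaces are borrowed from linear systems theory.

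\subsection*{Organization of the article} There are four further sections.

\noindent\ref{sec:prelim}. \emph{Characters and equivariant operators.} We fix notation and collect estimates on hyperbolic groups.

\noindent\ref{sec:division}. \emph{The division theorem.} We bound the distance from $v$ to $\ker T$ by a weighted norm of $Tv$.

\noindent\ref{sec:realization}. \emph{Compact realizations of kernel projections.} We construct the transfer operator.

\noindent\ref{sec:main}. \emph{Main results and applications.} We prove the results stated above and an approximation theorem for $L^2$-multiplicities.

\section{Characters and equivariant operators}\label{sec:prelim}

\subsection{Characters and ranks}
A \emph{character} of a group $G$ is a positive definite class function $\phi$ with $\phi(1)=1$. We give $\Ch(G)$ the topology of pointwise convergence. The GNS construction provides a von Neumann algebra $\mathcal N_\phi$ with a faithful normal tracial state, and a homomorphism $\pi_\phi$ from $G$ to its unitary group whose trace is $\phi$. Put $\cH_\phi=L^2(\mathcal N_\phi)$.

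A \emph{Hilbert module} is a closed subspace of $\cH_\phi\otimes H$, for some Hilbert space $H$, which is invariant under the right action of $\mathcal N_\phi$. It has a von Neumann dimension $\dim_\phi$. For a bounded module map, the dimensions of the kernel and of the closure of the image add up to the dimension of the domain. An $l\times k$ matrix $Z$ over $\ell^1(G)$ defines a module map $\pi_\phi(Z)\colon\cH_\phi^k\to\cH_\phi^l$. We put
\[
 \nul_\phi(Z)=\dim_\phi\ker\pi_\phi(Z),\qquad \rk_\phi(Z)=k-\nul_\phi(Z).
\]
For matrices over $\C[G]$ the next lemma can be found in \cite[\S2.6]{Kionke}.

\begin{lemma}\label{lem:semi}
The function $\phi\mapsto\nul_\phi(Z)$ is upper semi-continuous.
\end{lemma}
\begin{proof}
Choose $c>0$ such that $c\norm{\pi_\phi(Z)}^2\leq1$ for all $\phi$. The spectral theorem gives
\begin{equation}\label{eq:moments}
 \nul_\phi(Z)=\inf_n\;(\Tr\otimes\phi)\bigl((1-cZ^*Z)^n\bigr).
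\end{equation}
Each term is the pairing of $\phi$ with an element of $\ell^1(G)$. It is continuous in $\phi$, because $|\phi|\leq1$.
\end{proof}

\subsection{Estimates on hyperbolic groups}
From now on $G$ is hyperbolic, with a finite symmetric generating set $\Sigma$ and word metric $d(x,y)=|x^{-1}y|$. We write $S_m$ for the sphere of radius $m$ about $1$, and
\[
 (x|y)_o=\tfrac12\bigl(d(o,x)+d(o,y)-d(x,y)\bigr),\qquad (x|y)=(x|y)_1 .
\]
Fix $\delta\geq0$ such that $(x|y)_o\geq\min\{(x|z)_o,(z|y)_o\}-\delta$ for all $x,y,z,o\in G$.

We use two standard facts; see \cite[\S3]{BMM} for proofs. First, there are $a>0$ and a totally bounded metric $\sigma$ on $G$ with
\begin{equation}\label{eq:visual}
 \tfrac12e^{-a(x|y)}\leq\sigma(x,y)\leq e^{-a(x|y)}\qquad(x\neq y).
\end{equation}
Second, the Haagerup inequality holds \cite{dlH}: if $\alpha$ is supported on $S_m$, then left and right convolution by $\alpha$ on $\ell^2(G)$ have norm $\lesssim(1+m)\norm\alpha$.

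For a countable set $I$ let $\ell^2_I=\ell^2(G;\ell^2(I))$. An operator $K$ between two such spaces has blocks $K(y,z)$, indexed by $y,z\in G$. Functions on $G$, such as the indicator function $1_E$ of a set $E$, act by multiplication.

\begin{lemma}[cf.\ {\cite[\S3]{BMM}}]\label{lem:kernels}
Suppose that $\norm{K(y,z)}_\HS\leq\beta(y^{-1}z)$ with $\beta\in\ell^2(G)$.
\begin{enumerate}
\item The operator norms of $K1_{S_m}$ and $1_{S_m}K$ are $\lesssim(1+m)\norm\beta$.
\item If $K(y,z)=0$ whenever $(y|z)>b$, then their Hilbert--Schmidt norms are $\lesssim_b\norm\beta$.
\item We have $\norm K\lesssim\norm{(1+|\cdot|)^2\beta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $y\mapsto\norm{Kv(y)}$ is bounded by the convolution of $z\mapsto\norm{v(z)}$ with $g\mapsto\beta(g^{-1})$. The Haagerup inequality gives (1) for $K1_{S_m}$. It also gives (3), after we split $\beta$ into spheres and apply the Cauchy--Schwarz inequality.

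For (2), fix $g$ and consider the pairs with $y^{-1}z=g$, $|z|=m$ and $(y|z)\leq b$. They satisfy $(z^{-1}|g^{-1})=m-(y|z)\geq m-b$. Hence the possible elements $z^{-1}$ form a set of diameter at most $2b+2\delta$, and the number of pairs is bounded in terms of $b$. The statements on $1_{S_m}K$ follow by taking adjoints.
\end{proof}

\subsection{Equivariant operators}
Let $(\lambda(g)v)(x)=v(g^{-1}x)$ and $(\rho(g)v)(x)=v(xg)$. A bounded operator $B\colon\ell^2_I\to\ell^2_J$ is \emph{equivariant} if it commutes with $\lambda$. Its blocks then have the form $B(x,y)=B_{x^{-1}y}$. A matrix $T=\sum_bT_b\,b$ over $\C[G]$ acts as the equivariant operator $\sum_bT_b\,\rho(b)$; we use $\rho$ as the model for $\pi_\reg$. We write $P_B$ for the projection onto $(\ker B)^\perp$, and $\im B$ for the image of $B$, without closure.

The \emph{columns} of $B$ are the vectors $Be_i$, where $e_i$ $(i\in I)$ are the basis vectors supported at $1$. For a weight $\omega\colon[0,\infty)\to[1,\infty)$ put
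\[
 \norm v_\omega=\norm{\omega(|\cdot|)v},\qquad
 |B|_\omega^2=\sum_i\norm{Be_i}_\omega^2=\sum_g\omega(|g|)^2\norm{B_g}_\HS^2 .
\]
These quantities may be infinite. For $\omega(n)=(1+n)^p$ we use the subscript $(p)$. A vector or an operator is \emph{rapidly decaying} if all these polynomial norms are finite.

By Lemma~\ref{lem:kernels}(3) we have $\norm B\lesssim|B|_{(2)}$, and every family of vectors with $\sum_i\norm{b_i}_{(2)}^2<\infty$ is the family of columns of an equivariant operator. Since $(1+|gh|)^p\lesssim_p(1+|g|)^p+(1+|h|)^p$, the same estimate gives
\begin{equation}\label{eq:algebra}
 |BC|_{(p)}\lesssim_p|B|_{(p)}\,|C|_{(p)}\qquad(p\geq2).
\end{equation}
If $B$ and $C$ have the same target, then $(B,C)$ denotes the operator $(v,v')\mapsto Bv+Cv'$.

\section{The division theorem}\label{sec:division}

Put $\eta(n)=e^{an/2}$. The goal of this section is the following inequality.

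\begin{theorem}\label{thm:division}
For every $T\in M_{l,k}(\C[G])$ there is $\kappa>0$ such that
\[
 \norm{P_Tv}\leq\kappa\norm{Tv}_\eta\qquad\text{for all }v\in\ell^2(G)^k .
\]
Moreover, $P_T$ is rapidly decaying.
\end{theorem}

\subsection{Coercive operators}
In this subsection $\theta$ is one of the two weights $\eta(n)$ and $(1+n)^2$. Both are submultiplicative. For $q\geq 0$ define
\[
 \theta_q(n)=\sup_{0\leq t\leq n}\theta(n-t)(1+t)^q .
\]

\begin{definition}
An equivariant operator $B$ is \emph{$\theta$-tame} if $|B|_{\theta_q}<\infty$ for all $q$. It is \emph{$\theta$-coercive} with constant $\kappa$ if $\norm{P_Bv}\leq\kappa\norm{Bv}_\theta$ for all $v$.
\end{definition}

For $\theta=\eta$, tameness means $|B|_\eta<\infty$. For the polynomial weight it means rapid decay.

\begin{proposition}[cf.\ {\cite[\S\S5--6]{BMM}}]\label{prop:decay}
Let $B$ be $\theta$-tame and $\theta$-coercive with constant $\kappa$. Then $P_B$ is rapidly decaying. Each $|P_B|_{(p)}$ is bounded in terms of $G$, $p$, $\kappa$ and upper bounds for the numbers $|B|_{\theta_q}$.
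\end{proposition}
\begin{proof}
Write $P=P_B$. Coercivity, applied to the vectors $e_i$, gives $|P|_{(0)}\leq\kappa|B|_\theta$. It therefore suffices to prove
\begin{equation}\label{eq:gain}
 |P|_{(p+1/2)}\lesssim1+|P|_{(p)}\qquad(p\geq0),
\end{equation}
where implied constants depend only on the data in the statement. We regard $\theta(|\cdot|)$ and $\Lambda=1+|\cdot|$ as multiplication operators, and denote the first by $\theta$.

\emph{Step 1.} Let $E\subseteq G$ and let $f\colon G\to[0,1]$ be $12$-Lipschitz for $\sigma$, with $f(z)=0$ whenever $\sigma(z,E)\leq1/12$. We claim that
\begin{equation}\label{eq:block}
 \norm{PfP1_E\Lambda^p}_\HS\lesssim1+|P|_{(p)} .
\end{equation}
Put $D=Bf-fB$. From $BP=B$ and $f1_E=0$ we get $BfP1_E=D(P-1)1_E$. By coercivity it is enough to bound $\norm{\theta D(P-1)1_E\Lambda^p}_\HS$.

Let $q=p+3$ and $K=\theta D\Lambda^q$. For $y,z\in G$ put $t=(y|z)$. The numbers $|y|-t$ and $|z|-t$ are non-negative with sum $d(y,z)$. Thus \eqref{eq:visual} gives
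\[
 \theta(|y|)\,|f(y)-f(z)|\,(1+|z|)^q
 \leq12e^{-at}\theta(t)(1+t)^q\,\theta_q(d(y,z))
 \lesssim\theta_q(d(y,z)).
\]
So Lemma~\ref{lem:kernels} applies to $K$ with $\norm\beta\lesssim|B|_{\theta_q}$.

Split $S_m=S_m'\sqcup S_m''$, where $S_m'$ consists of the points with $\sigma(z,E)\leq1/24$. By \eqref{eq:visual}, the Gromov products between $S_m'$ and $\supp f$, and those between $S_m''$ and $E$, are at most $a^{-1}\log24$. Since $f$ vanishes on $S_m'$, Lemma~\ref{lem:kernels} yields
\begin{align*}
 \norm{K1_{S_m'}}_\HS&\lesssim1,&
 \norm{1_{S_m'}(P-1)1_E\Lambda^p}&\lesssim(1+m)^{p+1}(1+|P|_{(p)}),\\
 \norm{K1_{S_m''}}&\lesssim1+m,&
 \norm{1_{S_m''}(P-1)1_E\Lambda^p}_\HS&\lesssim|P|_{(p)} .
\end{align*}
In the upper right estimate we used $1+|x|\leq(1+m)(1+d(z,x))$ for $z\in S_m$. In the lower right one we used $S_m''\cap E=\emptyset$ and $1+|x|\lesssim1+d(z,x)$ for $z\in S_m''$, $x\in E$. Now \eqref{eq:block} follows by inserting these bounds into
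\[
 \theta D(P-1)1_E\Lambda^p=\sum_m(1+m)^{-q}\,K\,(1_{S_m'}+1_{S_m''})\,(P-1)1_E\Lambda^p .
\]

\emph{Step 2.} Cover $G$ by finitely many sets of $\sigma$-diameter at most $1/8$. If $x\neq y$ and $(x|y)=0$, then $x\in E$ and $y\in F$ for two of these sets with $\sigma(E,F)\geq1/4$. For each such pair of sets there is a function $f$ such that both $(E,f)$ and $(F,1-f)$ are as in Step~1. Since $P=PfP+P(1-f)P$, we have
\[
 \norm{P(y,x)}_\HS\leq\norm{(PfP)(y,x)}_\HS+\norm{(P(1-f)P)(x,y)}_\HS .
\]
Hence \eqref{eq:block} implies
\[
 \sum_{x\neq y,\ (x|y)=0}\bigl(1+\min\{|x|,|y|\}\bigr)^{2p}\,\norm{P_{y^{-1}x}}_\HS^2\lesssim(1+|P|_{(p)})^2 .
\]
If $|g|\geq3$, the cuts $g=y^{-1}x$ in the middle third of a geodesic word contribute $\gtrsim|g|^{2p+1}\norm{P_g}_\HS^2$ to this sum. This proves \eqref{eq:gain}.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $B$ and $C$ be $\theta$-tame operators with the same target. Suppose that there is $\kappa$ such that every $w\in\im(B,C)$ with $\norm w_\theta<\infty$ has the form $w=Bv$ with $\norm v\leq\kappa\norm w_\theta$. Then $C=BC^\flat$ for a rapidly decaying equivariant operator $C^\flat$ with image in $\im P_B$.
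\end{lemma}
\begin{proof}
For $0<\varepsilon\leq1$ the operator $(B,\varepsilon C)$ is $\theta$-coercive with constant $\kappa$. Write the restriction of $P_{(B,\varepsilon C)}$ to the second summand as $v\mapsto(X_\varepsilon v,Y_\varepsilon v)$. Then
\[
 \varepsilon C=BX_\varepsilon+\varepsilon CY_\varepsilon,\qquad \im X_\varepsilon\subseteq(\ker B)^\perp .
\]
By Proposition~\ref{prop:decay}, $|X_\varepsilon|_{(p)}$ and $|Y_\varepsilon|_{(p)}$ are bounded independently of $\varepsilon$. Coercivity gives $|Y_\varepsilon|_{(0)}\leq\kappa\varepsilon|C|_\theta$. So $|Y_\varepsilon|_{(p)}^2\leq|Y_\varepsilon|_{(0)}|Y_\varepsilon|_{(2p)}$ tends to zero with $\varepsilon$.

Fix $p\geq2$. For small $\varepsilon$ the series $C^\flat=\varepsilon^{-1}\sum_{n\geq0}X_\varepsilon Y_\varepsilon^n$ converges in $|\cdot|_{(p)}$ by \eqref{eq:algebra}. It satisfies $C=BC^\flat$ and has image in $\im P_B$. These two properties determine $C^\flat$, which is therefore independent of $p$.
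\end{proof}

\subsection{The variational lemma}
Let $\mathcal E$ be the Hilbert space of vectors $w\in\ell^2(G)^l$ with $\norm w_\eta<\infty$. A \emph{frame in} a subset $X\subseteq\mathcal E$ is an equivariant operator $B$ with $|B|_\eta<\infty$ whose columns lie in $X$.

\begin{lemma}[cf.\ {\cite[\S4]{BMM}}]\label{lem:variational}
For every closed subspace $X\subseteq\mathcal E$ there is a frame $B$ in $X$ such that every $w\in X$ has the form $w=Bv$ with $\norm v\leq\sqrt l\,\norm w_\eta$.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the set of operators $BB^*$, where $B$ is a frame in $X$ with $|B|_\eta\leq1$. We first check that $\mathcal A$ is convex and norm compact. To a frame with columns $b_i$ attach the operator $\varrho=\sum_i\langle\,\cdot\,,b_i\rangle_\eta b_i$ on $X$. This yields exactly the positive operators of trace at most one, which form a compact convex set in the weak operator topology. Let $B_R$ be obtained by truncating the columns to the ball of radius $R$. Then $B_RB_R^*$ is a linear function of finitely many matrix coefficients of $\varrho$. Also $\norm{B-B_R}\lesssim|B-B_R|_{(2)}\to0$ uniformly. Hence $BB^*$ is a norm continuous affine function of $\varrho$.

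Let $\tau$ be the unnormalized von Neumann trace on $\ell^2(G)^l$. Choose $A_\varepsilon\in\mathcal A$ maximizing $\tau(\log(A+\varepsilon))$. Differentiating in the direction of $A'\in\mathcal A$ gives
\[
 \tau\bigl((A_\varepsilon+\varepsilon)^{-1}A'\bigr)\leq\tau\bigl((A_\varepsilon+\varepsilon)^{-1}A_\varepsilon\bigr)\leq l .
\]
Consequently $\tau((A_\varepsilon+t)^{-1}A')\leq l$ for $t\geq\varepsilon$. A limit point $A=BB^*$ of the $A_\varepsilon$, as $\varepsilon\to0$, satisfies this for all $t>0$.

Let $w\in X$ with $\norm w_\eta=1$, and let $A'$ come from the frame with the single column $w$. We obtain $\langle(A+t)^{-1}w,w\rangle\leq l$. The vectors $v_t=B^*(A+t)^{-1}w$ thus satisfy $\norm{v_t}^2\leq l$ and $\norm{Bv_t-w}^2\leq tl$. A weak limit point as $t\to0$ is the required $v$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:division}}
We may assume $T\neq0$. Call a non-empty set $X\subseteq\mathcal E$ \emph{solid} if $\mathcal E\cap\im C\subseteq X$ for every frame $C$ in $X$. A solid set is a linear subspace. It is also closed: if $w_n\in X$ and $\norm{w_{n+1}-w_n}_\eta\leq4^{-n}$, then $\lim w_n$ lies in the image of the frame with columns $w_1$ and $2^n(w_{n+1}-w_n)$.

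Let $X$ be the intersection of all solid sets containing the columns of $T$; it is solid. Choose $B$ as in Lemma~\ref{lem:variational} and put $P=P_B$. Since $X$ is solid, Lemma~\ref{lem:factor} with $\theta=\eta$ applies to every frame $C$ in $X$. It gives a rapidly decaying $C^\flat$ with $C=BC^\flat$. In particular, each $w\in X$ has a unique preimage $w^\flat\in\im P$, which is rapidly decaying, and $B^\flat=P$. We shall prove that
\begin{equation}\label{eq:onto}
 \im T^\flat=\im P .
\end{equation}

Call a set of rapidly decaying vectors in $\im P$ \emph{spanning} if finitely many of them are the columns of an operator with image $\im P$. If a rapidly decaying operator has image $\im P$, then its set of columns is spanning. Indeed, the operator is a norm limit of the operators obtained by keeping finitely many columns, and surjectivity is an open condition.

Suppose that \eqref{eq:onto} fails. By Zorn's lemma the columns of $T^\flat$ lie in a maximal non-spanning set $\cY$. We claim that
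\[
 Y=\{w\in X: w^\flat\in\cY\}
\]
is solid. Let $C$ be a frame in $Y$ and let $w=Cv\in\mathcal E$. Then $w\in X$ and $w^\flat=C^\flat v$. Assume that $w^\flat\notin\cY$, and let $W$ be the operator with the single column $w^\flat$. By maximality there is an operator $F$ with finitely many columns, all in $\cY$, such that $\im(F,W)=\im P$. The pseudo-inverse of $(F,W)$ provides bounded equivariant operators $Z_0,Z_1$ with $P=FZ_0+WZ_1$.

Let $z\in\im P$ with $\norm z_{(2)}<\infty$, and put $\zeta=Z_1z\in\ell^2(G)$. Right convolution by $\zeta$ is the composite of $Z_1$ and the operator with the single column $z$, so it has norm $\lesssim\norm z_{(2)}$. Left convolution $\lambda(\zeta)$ has the same norm, and it commutes with equivariant operators. Hence $W\zeta=\lambda(\zeta)w^\flat=C^\flat\lambda(\zeta)v$, and
\[
 z=(F,C^\flat)\bigl(Z_0z,\ \lambda(\zeta)v\bigr),\qquad
 \norm{Z_0z}+\norm{\lambda(\zeta)v}\lesssim\norm z_{(2)},
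\]
with a constant independent of $z$. Thus Lemma~\ref{lem:factor}, now with the polynomial weight, applies to the operators $(F,C^\flat)$ and $P$. It shows that $\im(F,C^\flat)=\im P$. All columns of $(F,C^\flat)$ lie in $\cY$, so $\cY$ is spanning. This contradiction proves the claim.

The minimality of $X$ now gives $Y=X$. Then $\cY$ contains the columns of $B^\flat=P$, which are spanning. This contradiction proves \eqref{eq:onto}.

Finally, $T^\flat$ has closed image and the same kernel as $T$. If $\norm{Tv}_\eta<\infty$, then $Tv\in X$, and Lemma~\ref{lem:variational} gives
\[
 \norm{P_Tv}\lesssim\norm{T^\flat v}=\norm{(Tv)^\flat}\leq\sqrt l\,\norm{Tv}_\eta .
\]
Rapid decay of $P_T$ follows from Proposition~\ref{prop:decay}. \qed

\section{Compact realizations of kernel projections}\label{sec:realization}

Fix a non-zero matrix $T=\sum_bT_b\,b\in M_{l,k}(\C[G])$, supported in the ball of integer radius $r$. From now on $b$ runs through $\supp T$. Put $P=P_T$, and let $Q=1-P$ be the projection onto $\ker T$.

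\subsection{Local seminorms}
For $U\subseteq G$ let $\Pi_U$ be the projection onto the closed subspace
\[
 N_U=\{v\in\im P:\supp Tv\subseteq U\}.
\]
Define a Hilbert seminorm on $\ell^2(G)^k$ by
\[
 \norm\xi_U^2=\norm{1_UQ\xi}^2+\norm{\Pi_U\xi}^2 .
\]
It increases with $U$, and $\norm{\lambda(g)\xi}_{gU}=\norm\xi_U$. The next lemma is the step where the finite support of $T$ is essential.

\begin{lemma}\label{lem:compact}
Let $U,U'\subseteq G$. Let $f\colon G\to[0,1]$ be Lipschitz for $\sigma$, equal to $1$ on $U'$, and equal to $0$ at all points within word distance $r$ of $G\setminus U$. Then every sequence in $\{\xi:f\xi=0\}$ which is bounded for $\norm\cdot_U$ has a subsequence which is Cauchy for $\norm\cdot_{U'}$.
\end{lemma}
\begin{proof}
The commutator $D=Tf-fT$ has blocks $(f(y)-f(x))T_{x^{-1}y}$. They vanish unless $d(x,y)\leq r$ and $x,y\in U$, and they are $O(e^{-a|x|})$. Hence $D=1_UD1_U$, and $D_\eta=\eta(|\cdot|)D$ is a compact operator.

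For $u\in\ker T$ we have $Tfu=Du$. For $v\in N_{U'}$ we have $T(1-f)v=-Dv$. So there are operators
\[
 R_1\colon\ker T\to N_U,\ \ u\mapsto Pfu,\qquad
 R_2\colon N_{U'}\to N_U,\ \ v\mapsto P(1-f)v .
\]
Theorem~\ref{thm:division} gives
\begin{equation}\label{eq:local}
 \norm{R_1u}\leq\kappa\norm{D_\eta1_Uu},\qquad \norm{R_2v}\leq\kappa\norm{D_\eta v}.
\end{equation}
In particular, $R_1$ and $R_2$ are compact.

Let $f\xi=0$ and $u=Q\xi$, so that $fu=-fP\xi$. For $u'\in\ker T$ we get $\langle fu,u'\rangle=-\langle\xi,R_1u'\rangle$. This means $Qfu=-R_1^*\Pi_U\xi$, and therefore
\begin{equation}\label{eq:first}
 1_{U'}Q\xi=1_{U'}fu=1_{U'}\bigl(R_1u-R_1^*\Pi_U\xi\bigr).
\end{equation}
For $v\in N_{U'}$ we have $(1-f)v=R_2v-Qfv$. Hence $\langle\xi,v\rangle=\langle\xi,(1-f)v\rangle=\langle\xi,R_2v\rangle-\langle R_1u,v\rangle$, that is,
\begin{equation}\label{eq:second}
 \Pi_{U'}\xi=R_2^*\Pi_U\xi-\Pi_{U'}R_1u .
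\end{equation}
Along a sequence with $\norm\xi_U$ bounded, the vectors $1_Uu$ and $\Pi_U\xi$ are bounded. By \eqref{eq:local} and compactness, $R_1u$, $R_1^*\Pi_U\xi$ and $R_2^*\Pi_U\xi$ converge along a subsequence. Now use \eqref{eq:first} and \eqref{eq:second}.
\end{proof}

\subsection{The realization}
Order $\Sigma$ and let $\cL$ be the language of ShortLex normal forms. Evaluation $w\mapsto\bar w$ is a bijection from $\cL$ to $G$, the words of $\cL$ are geodesic, and $\cL$ is closed under taking subwords. Since $G$ is hyperbolic, $\cL$ is an automatic structure \cite[Thm.~3.4.5 and Cor.~2.5.2]{ECHLPT}. Thus $\cL$ is regular, and for each $g$ the padded pairs $(w,w')\in\cL\times\cL$ with $\bar w'=\bar wg$ form a regular language. Put
\[
 j_b(w)=|b\bar w^{-1}|-|w|=|\bar wb^{-1}|-|w|\in[-r,r].
\]
Prescribing the difference of lengths in a pair and projecting to the first word, we see that each set $\{w\in\cL:j_b(w)=j\}$ is regular.

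Given operators $M_s$ for $s\in\Sigma$ and a word $w=s_1\cdots s_n$, we write $M_w=M_{s_n}\cdots M_{s_1}$.

\begin{proposition}\label{prop:realization}
There are a Hilbert space $H$, an integer $L\geq1$ and bounded operators $M_s\colon H\to H$, $\iota\colon\C^k\to H$ and $O,O_{b,j}\colon H\to\C^k$, where $|j|\leq r$, with the following properties.
\begin{enumerate}
\item If $w\notin\cL$, then $M_w=0$. If $|w|=L$, then $M_w$ is compact.
\item For each $b$ we have $\sum_jO_{b,j}=O$. For $w\in\cL$ the matrix $O_{b,j}M_w\iota$ equals $Q_{\bar w^{-1}}$ if $j=j_b(w)$, and is zero otherwise.
\item The span $H_0$ of the images of the maps $M_w\iota$ is dense in $H$, and the maps $O_{b,j}M_w$ separate the points of $H$.
\end{enumerate}
\end{proposition}
\begin{proof}
A product of finite deterministic automata gives a map $w\mapsto c(w)$ from $\cL$ onto a finite set of states, with the following property. The state $c(w)$ determines the numbers $j_b(w)$, the letters $s$ with $ws\in\cL$, and the states $c(ws)$ for these letters. We say that such a letter leads from $c(w)$ to $c(ws)$. For a state $c$ put
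\[
 A_c=\{\bar w^{-1}:c(w)=c\},\qquad
 U_c=\{y\in G:(x|y)\leq\delta\text{ for all }x\in A_c\}.
\]
Let $H_c$ be the Hausdorff completion of $\ell^2(A_c)^k$ for $\norm\cdot_{U_c}$, and let $H=\bigoplus_cH_c$.

Suppose that $s$ leads from $c$ to $c'$. Then $s^{-1}A_c\subseteq A_{c'}$, and $d(s,x)=|x|+1$ for $x\in A_c$. For $y\in sU_{c'}$ it follows that $(x|y)\leq(x|y)_s\leq\delta$. So $sU_{c'}\subseteq U_c$, and $\lambda(s^{-1})$ induces a contraction $H_c\to H_{c'}$. This defines $M_s$ on $H_c$. If $s$ cannot be read in state $c$, let $M_s$ vanish on $H_c$. Then $M_w=0$ unless $w$ is a subword of a word in $\cL$.

Fix an integer $L>4\delta+r$. Let a word $w$ of length $L$ lead from $c$ to $c'$, and put $g=\bar w$. Every $x\in A_c$ satisfies $(x|g)=0$ and $(x|1)_g=L$. Hyperbolicity has two consequences.
\begin{itemize}
\item If $y\notin U_c$, then $(x|y)>\delta$ for some $x\in A_c$, so $(y|g)\leq\delta$.
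\item If $y\in gU_{c'}$, then $(x|y)_g\leq\delta$ for $x\in A_c$. So $(1|y)_g\leq2\delta$, which means $(y|g)\geq L-2\delta$.
\end{itemize}
The set $E=\{y:(y|g)\leq\delta+r\}$ therefore contains $A_c$ and the $r$-neighbourhood of $G\setminus U_c$. The set $F=\{y:(y|g)\geq L-2\delta\}$ contains $gU_{c'}$. They are disjoint, and Gromov products between them are at most $2\delta+r$. By \eqref{eq:visual} we have $\sigma(E,F)>0$, so there is a $\sigma$-Lipschitz function $G\to[0,1]$ which is $0$ on $E$ and $1$ on $F$. Lemma~\ref{lem:compact}, with $U=U_c$ and $U'=gU_{c'}$, shows that $M_w\colon H_c\to H_{c'}$ is compact. This proves (1).

Let $\iota$ send a vector in $\C^k$ to the function with that value at $1$ and zero elsewhere, in the summand of the empty word. On each $H_c$ put $O\xi=(Q\xi)(1)$; this is bounded because $1\in U_c$. Let $O_{b,j}$ agree with $O$ on the summands whose state has $j_b=j$, and vanish on the others. For $w\in\cL$, the map $M_w\iota$ places a vector at the point $\bar w^{-1}$ in the summand $H_{c(w)}$. This proves (2).

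To arrange (3), replace $H$ by the closure of $H_0$, and then divide by the common kernel of the maps $O_{b,j}M_w$. Both subspaces are invariant under all $M_s$, so (1) and (2) are preserved.
\end{proof}

\subsection{The transfer operator}
Define
\[
 \bM=\sum_{s\in\Sigma}s^{-1}\otimes M_s\in\C[G]\otimes\mathcal B(H),
 \qquad\text{so that}\qquad
 \bM^n=\sum_{w\in\cL,\ |w|=n}\bar w^{-1}\otimes M_w .
\]
We write $\iota$, $O$, \dots\ for $1\otimes\iota$, $1\otimes O$, \dots. The finitely many coefficients of $\bM^L$ are compact. Hence there is a projection $\Pi$ onto a finite dimensional subspace of $H_0$ such that
\begin{equation}\label{eq:split}
 \bM^L=F+R,\qquad F=\Pi\bM^L\Pi,\qquad \norm R_{\ell^1(G;\mathcal B(H))}\leq\tfrac12 .
\end{equation}

\begin{lemma}\label{lem:regular}
In the regular representation $\rho$, the operator $\bM$ has spectral radius less than one, and $O(1-\bM)^{-1}\iota=Q$.
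\end{lemma}
\begin{proof}
For $h\in H$ put
\[
 \alpha_n(h)=\sum_{|w|=n}\norm{M_wh}^2,\qquad
 \beta_n(h)=\sum_{|w|=n}\sum_{b,j}\norm{O_{b,j}M_wh}^2 .
\]
There is $N$ such that $\alpha_L(h)\leq\frac12\norm h^2+N\sum_{i\leq N}\beta_i(h)$ for all $h$. Otherwise, choose unit vectors $h_N$ violating this. Then $\beta_i(h_N)\to0$ for every $i$, so $h_N\to0$ weakly by Proposition~\ref{prop:realization}(3). Compactness gives $\alpha_L(h_N)\to0$, a contradiction. Applying the inequality to the vectors $M_wh$ and summing, we find
\[
 \alpha_{n+L}(h)\leq\tfrac12\alpha_n(h)+N\sum_{i\leq N}\beta_{n+i}(h).
\]
Let $h\in H_0$. Since $Q$ is rapidly decaying, $\beta_n(h)$ decreases faster than every power of $n$, by Proposition~\ref{prop:realization}(2). The same then holds for $\alpha_n(h)$.

Distinct words of $\cL$ represent distinct elements. So Lemma~\ref{lem:kernels}(3), applied to an orthonormal basis of $\Pi H$, shows that $\norm{\bM^n\Pi}\to0$ in the regular representation. The telescoping identity
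\[
 \bM^{Ln}=R^n+\sum_{i=0}^{n-1}\bM^{Li}\,\Pi F\,R^{n-1-i}
\]
and $\norm R\leq\frac12$ now give $\norm{\bM^{Ln}}\to0$. This proves the first assertion. The second follows because $O\bM^n\iota=\sum_{|g|=n}g\otimes Q_g$.
\end{proof}

\section{Main results and applications}\label{sec:main}

\subsection{Kernel vectors in other representations}
We keep the notation of Section~\ref{sec:realization}. Let $\phi$ be any character, and let all operators act through $\pi_\phi$. Let $\cR\subseteq\cH_\phi\otimes H$ be the closed span of the subspaces $\bM^n\iota(\cH_\phi^k)$, $n\geq0$. It is an $\bM$-invariant Hilbert module.

\begin{lemma}\label{lem:identity}
If $\xi\in\cH_\phi^k$ and $x\in\cR$ satisfy $(1-\bM)x=\iota\xi$, then $TOx=0$.
\end{lemma}
\begin{proof}
For $|j|\leq r$ put $D_j=\sum_b b\otimes T_bO_{b,j}$, so that $\sum_jD_j=TO$. For every integer $n$, Proposition~\ref{prop:realization}(2) and $TQ=0$ give
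\begin{equation}\label{eq:graded}
 \sum_{j\leq n}D_j\bM^{n-j}\iota=\sum_{b,\,g\,:\,|bg|=n}bg\otimes T_bQ_g=0 .
\end{equation}
These sums are finite. So \eqref{eq:graded} is an identity over $\C[G]$, valid in every representation. For $n\geq r$ it says that $\sum_jD_j\bM^{r-j}$ vanishes on $\cR$. Iterating $x=\iota\xi+\bM x$, we get for each $j$
\[
 x=\sum_{n=j}^{r-1}\bM^{n-j}\iota\xi+\bM^{r-j}x .
\]
Therefore
\[
 TOx=\sum_{n<r}\ \sum_{j\leq n}D_j\bM^{n-j}\iota\xi+\sum_jD_j\bM^{r-j}x=0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:dimension}
The module $\mathcal G=\{(\xi,x)\in\cH_\phi^k\oplus\cR:(1-\bM^L)x=\iota\xi\}$ has dimension at least $k$.
\end{lemma}
\begin{proof}
Let $p$ be the projection onto $\cR$. By \eqref{eq:split}, the operator $J=1-pR$ is invertible on $\cR$. Since $\cR$ is $\bM$-invariant, $1-\bM^L=J-pF$ on $\cR$. Let $\mathcal W$ be the closure of
\[
 J^{-1}\bigl(p(\cH_\phi\otimes\Pi H)+\iota(\cH_\phi^k)\bigr).
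\]
It has finite von Neumann dimension. The module map
\[
 \cH_\phi^k\oplus\mathcal W\to\mathcal W,\qquad(\xi,x)\mapsto x-J^{-1}(pFx+\iota\xi)
\]
thus has a kernel of dimension at least $k$. This kernel lies in $\mathcal G$.
\end{proof}

\subsection{The approximation theorems}

\begin{proof}[Proof of Theorem \ref{thm:certificate}]
If $T=0$, take $Z=1$. Otherwise put $O'=O(1+\bM+\dots+\bM^{L-1})$ and
\[
 \mathcal Z_\phi=\{(\xi,x)\in\cH_\phi^k\oplus(\cH_\phi\otimes H):(1-\bM^L)x=\iota\xi,\ O'x=0\}.
\]
For $(\xi,x)\in\mathcal G$, Lemma~\ref{lem:identity} applies to $(1+\bM+\dots+\bM^{L-1})x$. So $(\xi,x)\mapsto O'x$ maps $\mathcal G$ into $\ker\pi_\phi(T)$, and its kernel lies in $\mathcal Z_\phi$. Lemma~\ref{lem:dimension} gives $k\leq\nul_\phi(T)+\dim_\phi\mathcal Z_\phi$, that is,
\begin{equation}\label{eq:bound}
 \rk_\phi(T)\leq\dim_\phi\mathcal Z_\phi .
\end{equation}
For the regular character, $1-\bM^L$ is invertible and $O'(1-\bM^L)^{-1}\iota=Q$, by Lemma~\ref{lem:regular}. Hence $\mathcal Z_\reg\cong\ker Q$, and \eqref{eq:bound} is an equality.

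It remains to describe $\mathcal Z_\phi$ by a finite matrix. For $\xi\in\cH_\phi^k$ and $y\in\cH_\phi\otimes\Pi H$ put
\[
 x(\xi,y)=(1-R)^{-1}(\iota\xi+Fy),\qquad
 Z(\xi,y)=\bigl(y-\Pi x(\xi,y),\ O'x(\xi,y)\bigr).
\]
The series $\sum_nR^n$ converges in $\ell^1(G;\mathcal B(H))$, and $\Pi H$ is finite dimensional. So $Z$ is given by a finite matrix over $\ell^1(G)$ which does not depend on $\phi$. By \eqref{eq:split}, the maps $(\xi,x)\mapsto(\xi,\Pi x)$ and $(\xi,y)\mapsto(\xi,x(\xi,y))$ are mutually inverse module isomorphisms between $\mathcal Z_\phi$ and $\ker\pi_\phi(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\phi_n\to\reg$. Theorem~\ref{thm:certificate} and Lemma~\ref{lem:semi}, applied to $T$ and to $Z$, give
\begin{align*}
 \rk_\reg(T)&\leq\liminf_n\rk_{\phi_n}(T)\leq\limsup_n\rk_{\phi_n}(T)\\
 &\leq\limsup_n\nul_{\phi_n}(Z)\leq\nul_\reg(Z)=\rk_\reg(T).\qedhere
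\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}]
The indicator functions of the $\Gamma_n$ are characters converging to $\reg$. This gives the statement on ranks. The complex cellular chains of a proper $G$-CW-complex of finite type are finitely generated projective $\C[G]$-modules. After adding complementary projective modules, the rank and the nullity of each boundary map become the rank and the nullity of suitable matrices, for all characters at once \cite[\S2.3]{Kionke}. This gives \eqref{eq:conj}.
\end{proof}

\subsection{Twisted homology and Dehn fillings}

\begin{proof}[Proof of Corollary \ref{cor:unitary}]
Let $\phi_n$ be the normalized character of $V_n$. By \eqref{eq:moments}, $\rk_{\phi_n}(T)$ is the rank of $T$ in the representation $V_n$, divided by $\dim V_n$. A contractible Rips complex provides a resolution of $\C$ by finitely generated projective $\C[G]$-modules. Apply Theorem~\ref{thm:main} to its boundary maps as above.
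\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:filling}]
The group $G$ is hyperbolic relative to $\langle g\rangle$. Put $\Gamma_n=\langle\!\langle g^n\rangle\!\rangle$ and $G_n=G/\Gamma_n$. By the Dehn filling theorem \cite{Osin}, each non-trivial element lies in only finitely many $\Gamma_n$, and the image $C_n$ of $\langle g\rangle$ in $G_n$ has order $n$ for large $n$. By the Cohen--Lyndon theorem of \cite{Sun}, for large $n$ the group $\Gamma_n$ is a free product of conjugates of $\langle g^n\rangle$, one for each coset in $G_n/C_n$.

Let $X$ be a contractible free cocompact $G$-CW-complex. The reduced complex homology of $X/\Gamma_n$ is concentrated in degree one. There it is the projective module $\C[G_n/C_n]$, of von Neumann dimension $1/n$. Adding this module to the chain complex in degree two, we obtain a projective resolution of $\C$ over $\C[G_n]$. Hence
\[
 \bigl|b_p^{(2)}(G_n)-b_p^{(2)}(X/\Gamma_n;G_n)\bigr|\leq1/n,
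\]
and Theorem~\ref{thm:approx} applies.
\end{proof}

For torsion-free hyperbolic quotients, convergence becomes equality.

\begin{corollary}
Let $G$ be a torsion-free hyperbolic group and let $T$ be a matrix over $\C[G]$. There is a finite set $E\subseteq G\setminus\{1\}$ such that $\rk_{G/\Gamma}(T)=\rk_G(T)$ whenever $G/\Gamma$ is torsion-free hyperbolic and $\Gamma\cap E=\emptyset$.
\end{corollary}
\begin{proof}
Both ranks are integers by \cite[Thm.~A]{BMM}. By Theorem~\ref{thm:main} they differ by less than one if $E$ is large enough.
\end{proof}

\subsection{$L^2$-multiplicities}
Let $K\leq G$ be a finite subgroup and let $\chi$ be an irreducible character of $K$. Kionke \cite{Kionke} induces $\chi/\chi(1)$ to a character $\phi_\chi$ of $G$. He defines the $L^2$-multiplicity $m_p^{(2)}(\chi,X;G)$ as $\chi(1)/|K|$ times the $p$-th Betti number of $X$ with respect to $\phi_\chi$. His approximation theorem \cite[\S5.3]{Kionke} assumes that the quotients are sofic relative to $K$. For hyperbolic groups this hypothesis can be dropped.

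\begin{corollary}
Let $G$ be hyperbolic and let $X$ be a proper $G$-CW-complex of finite type. For every decreasing sequence of normal subgroups $\Gamma_n$ with trivial intersection,
\[
 \lim_{n\to\infty}m_p^{(2)}(\chi,X/\Gamma_n;G/\Gamma_n)=m_p^{(2)}(\chi,X;G).
\]
\end{corollary}
\begin{proof}
For large $n$ the group $K$ embeds in $G/\Gamma_n$. Let $\phi_{\chi,n}$ be the induced character of $G/\Gamma_n$, pulled back to $G$. Then $\phi_{\chi,n}\to\phi_\chi$ by \cite[\S4.3]{Kionke}. With $t_\chi=\chi(1)^2/|K|$ we have $\sum_\chi t_\chi\phi_{\chi,n}=1_{\Gamma_n}$ and $\sum_\chi t_\chi\phi_\chi=\reg$ \cite[\S5.2]{Kionke}. The rank is affine in the character \cite[\S2.6]{Kionke}. So Theorem~\ref{thm:approx} gives, for every matrix $T$,
\[
 \sum_\chi t_\chi\rk_{\phi_{\chi,n}}(T)\longrightarrow\sum_\chi t_\chi\rk_{\phi_\chi}(T).
\]
By Lemma~\ref{lem:semi}, the lower limit of each summand is at least the corresponding summand on the right. Hence each summand converges. Apply this to the boundary maps of $X$.
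\end{proof}

\end{document}
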